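# A character formula for the ten symmetry classes of plane partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight the lozenge tilings in each of the ten symmetry classes of boxed plane partitions by a family of free parameters, and prove that the generating function is a character of a classical group or a product of two such characters. The five cyclically symmetric classes obey the same formulas as the other five, with the height of the box replaced by the fraction $\frac23-n$. Setting the parameters to zero gives a unified proof of all ten product formulas. We also obtain multi-parameter versions of the factorization identities among the classes, and identities with the partition function of alternating sign matrices.

## 1. Introduction

Plane partitions in a box, or lozenge tilings of a hexagon, fall into ten symmetry classes [22], and each class is counted by a product. These products were established by a variety of methods, the last three by Andrews [1], Kuperberg [12] and Stembridge [25]; see the survey [11]. Finding one proof for all ten is a long-standing problem (see [3], [6]). Kuperberg [13] derived four of them from representations of $\mathfrak{sl}_2$. The five classes without cyclic symmetry are accessible through minuscule representations [20], [24]. Ciucu and Krattenthaler [4] treated five and a half classes by tiling methods. None of these approaches reaches the totally symmetric class.

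In [6], Ciucu and Krattenthaler suggest approaching the problem through direct relations between the classes. They show, even for hexagons with certain holes, that the number of all tilings is the number of symmetric ones times the number of transpose-complementary ones. Three further identities of this kind are collected in [3].

In this paper we use a relation of another kind. The number of symmetric plane partitions in an $n\times n\times c$ box is the polynomial
$$
S(n,c)=\prod_{1\le j\le l\le n}\frac{c+j+l-1}{j+l-1}.
$$
It turns out that the number of totally symmetric plane partitions in an $n\times n\times n$ box is
$$
3^{\lfloor n(3n+2)/4\rfloor}\,\bigl|S\bigl(n,\tfrac23-n\bigr)\bigr|. \tag{1.1}
$$
Each of the five cyclic classes arises in this way from its non-cyclic counterpart. Once noticed, (1.1) can be checked against the known formulas. We prove it beforehand, with free parameters, as an equality between the entries of two Pfaffians. A single Pfaffian identity then turns all ten generating functions into characters (Theorem 2.1), and Weyl's dimension formula gives the ten products (Theorem 2.2).

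The ten numbers are classical. So, in essence, is the non-cyclic half of Theorem 2.1 (see [16], [18], [20], [22]). To our knowledge, the cyclic half, the passage between the two halves, and the resulting common proof are new.

Several ingredients are borrowed. The plan of introducing spectral parameters and recognizing characters follows the work of Kuperberg [14] and Okada [19] on alternating sign matrices. Our weights and auxiliary functions are instances of the isoradial weights and discrete exponentials of Kenyon [10]. Parameters shifted by thirds also occur in the determinant evaluations of [8] and [21].

## 2. The character formula

Draw the triangular lattice with one family of lines horizontal. Call the down-pointing unit triangles *white* and the up-pointing ones *black*. For $n\ge1$ and $c\ge0$, consider the hexagon with two horizontal sides of length $c$ and four slanted sides of length $n$. Let $\tau$ and $\tau'$ be the reflections in its horizontal and vertical axes.

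Throughout, either $k=1$, or $k=3$ and $c=n$. A symmetry class consists of the tilings that are invariant under rotation by $2\pi/k$ and under further symmetries of one of five types.

| type | further symmetries | $k=1$ | $k=3$ |
|---|---|---|---|
| I | none | unrestricted | cyclically symmetric |
| II | $\tau$ | symmetric | totally symmetric |
| III | $\tau\tau'$ | self-complementary | cyclically symmetric, self-complementary |
| IV | $\tau'$ | transpose-complementary | cyclically symmetric, transpose-complementary |
| V | $\tau,\tau'$ | symmetric, self-complementary | totally symmetric, self-complementary |

We exclude the empty classes: types IV and V with $c$ odd, and type III with $n$ and $c$ odd. Boxes with three different sides are treated in Section 6. Put $r=\lfloor n/2\rfloor$, $r'=\lceil n/2\rceil$, $\eta=\pi/3$, and
$$
(\mu,\nu,\nu')=\begin{cases}\bigl(n+c,\ \lfloor\frac{n+c}2\rfloor,\ \lceil\frac{n+c}2\rceil\bigr),&k=1,\\[2pt] \bigl(\frac23,\frac13,\frac13\bigr),&k=3.\end{cases}
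$$

For $k=1$, the *sector* is the trapezoid below the horizontal axis, and the *cut* is that axis. For $k=3$, the sector is the triangle spanned by the center and the bottom side, and the cut consists of its two slanted sides. Number the rows of the sector $1,\dots,n$ from the top.

The *ports* are the white triangles in these rows that have an edge on the cut. For $k=1$ they lie in row 1. We label them by their abscissae $p=1-\mu,3-\mu,\dots,\mu-1$, measured from the vertical axis in half units. For $k=3$ they lie just outside the sector, and we label the ports at the right and left ends of row $p$ by $p$ and $-p$.

Let $G$ be the graph whose vertices are the ports and the unit triangles of the sector, and whose edges are the lozenges they form. A tiling induces a perfect matching of $G-S$ for some set $S$ of $n$ ports.

In a $\tau'$-invariant tiling the triangles on the vertical axis are matched among themselves, and this forces row $n$. Let $G^+$ be the part of $G$ in rows $1,\dots,n-1$ strictly to the right of the axis. The tiling induces a perfect matching of $G^+-S$ with $|S|=r$.

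Restricting to a fundamental domain identifies the tilings of each type with the following objects.

* I: pairs of perfect matchings of $G-S$, with the same $S$.
* II: perfect matchings of $G-S$, with $S$ arbitrary.
* III: perfect matchings of $G-S$, with $S=-S$.
* IV and V: as in I and II, with $G^+$ in place of $G$.

In types I and IV the second matching comes from the neighboring sector, reflected in the cut (in its right side if $k=3$).

We now define the weights. Give row $t$ a parameter $\alpha_t$, and row $t$ of the second sector a parameter $\alpha'_t$. In types IV and V take
$$
(\alpha_1,\dots,\alpha_{n-1})=(0,-x_1,x_1,\dots,-x_{r'-1},x_{r'-1}),\qquad \mathbf x=(0,x_1,\dots,x_{r'-1}),
$$
where both initial zeros are omitted if $n$ is odd. Define $\alpha'$ and $\mathbf x'$ from $x'$ in the same way.

A black triangle in row $t$ has a left, a right and a downward edge, with weights $L,R,D$. For $k=1$ let
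$$
L=e^{i\alpha_t},\qquad R=e^{-i\alpha_t},\qquad D=1 .
$$
For $k=3$ let $\beta=\alpha'$ in types I and IV, $\beta=\alpha$ in types II and V, and $\beta=-\alpha$ in type III. Let $\gamma=\beta$ in types I–III and $\gamma=-\beta$ in types IV and V. Denote by $(u,v)$ the black triangle of the sector that is $u$-th from the right and $v$-th from the left in its row $t=u+v-1$. Its weights are
$$
L=\sin(\eta+\alpha_t+\gamma_u),\qquad R=\sin(\eta-\alpha_t-\beta_v),\qquad D=\sin(\eta+\beta_v-\gamma_u).
$$
In the second sector, $\alpha$ and $\alpha'$ are exchanged.

The weight of a tiling is the product of the edge weights in its one or two matchings, with one amendment when $k=3$:

* In types I, III and IV a lozenge crossing the cut occurs twice, with equal weights. It is counted once.
* In types II and V such a lozenge has its weight $\sin(\eta\mp2\alpha_t)$ replaced by $\sin(\frac\eta2\mp\alpha_t)$.

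Let $Z_{\rm I},\dots,Z_{\rm V}$ be the resulting generating functions. When all parameters vanish, all tilings in a class have the same weight.

For a list $\theta=(\theta_1,\dots,\theta_m)$ put
$$
\Delta(\theta)=\prod_{j<l}\sin(\theta_l-\theta_j),\qquad \nabla(\theta)=\Delta(\theta)\prod_{j<l}\sin(\theta_j+\theta_l).
$$
For a set $E$ of $m$ real numbers, let $A^h_E(\theta)=\det\bigl(h(a\theta_j)\bigr)_{1\le j\le m,\,a\in E}$, where $h$ is $\sin$, $\cos$, or $\operatorname{cis}y=e^{iy}$. Define
$$
\mathrm{gl}_E=\frac{A_E^{\rm cis}}{\Delta},\qquad 
\mathrm{so}_E=\frac{A_E^{\sin}}{\nabla\prod_j\sin\theta_j},\qquad 
\mathrm{sp}_E=\frac{A_E^{\sin}}{\nabla\prod_j\sin2\theta_j}.
$$
Up to constant factors, these are Weyl's expressions for the characters of $\mathfrak{gl}_m$, $\mathfrak{so}_{2m+1}$ and $\mathfrak{sp}_{2m}$ in the variables $e^{2i\theta_j}$. Finally, let
$$
E_m(\lambda)=\{\lambda-m+1,\ \lambda-m+3,\ \dots,\ \lambda+m-1\}.
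$$
We write $\doteq$ for equality up to a nonzero factor that depends only on $n$, $k$ and the type.

**Theorem 2.1.** *For $k=1$ and for $k=3$ we have*
$$
\begin{aligned}
Z_{\rm I}&\doteq \mathrm{gl}_{kE_n(\mu)\cup kE_n(-\mu)}(\alpha,-\alpha'),\\
Z_{\rm II}&\doteq \mathrm{so}_{kE_n(\mu)}(\alpha),\\
Z_{\rm III}&\doteq \mathrm{gl}_{kF}(\alpha)\,\mathrm{gl}_{kF'}(\alpha),\\
Z_{\rm IV}&\doteq \mathrm{sp}_{kE_{n-1}(\mu)}(\mathbf x,x'),\\
Z_{\rm V}&\doteq \mathrm{so}_{kE_r(\nu)}(\mathbf x)\,\mathrm{sp}_{kE_{r'-1}(\nu')}(x).
\end{aligned}
$$
*Here $F=E_r(\nu)\cup E_r(-\nu)$ and $F'=E_r(\nu')\cup E_r(-\nu')$ if $n$ is even, while $F=-F'=E_{r'}(\nu)\cup E_r(-\nu')$ if $n$ is odd.*

In type V the symbols so and sp may be interchanged, and one of the two choices makes both factors genuine characters.

For example, the five totally symmetric plane partitions with $n=2$ have total weight $\frac{\sqrt3}8(1+2\cos2\alpha_1+2\cos2\alpha_2)$. This is a multiple of the character of the vector representation of $\mathfrak{so}_5$.

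Let
$$
B(m,m';z)=\prod_{j=1}^m\prod_{l=1}^{m'}\frac{z+j+l-1}{j+l-1}.
$$
Let $B^{\le}(m;z)$ and $B^{<}(m;z)$ be the parts of $B(m,m;z)$ with $j\le l$ and with $j<l$.

**Theorem 2.2.** *Define $P(n,c)$ and $\epsilon(n)$ by the following table.*

| type | I | II | III | IV | V |
|---|---|---|---|---|---|
| $P(n,c)$ | $B(n,n;c)$ | $B^\le(n;c)$ | $B(r,r';\frac c2)^2$ | $B^<(n;c)$ | $B(r,r';\frac c2)$ |
| $\epsilon(n)$ | $\frac{n(3n-1)}2$ | $\lfloor\frac{n(3n+2)}4\rfloor$ | $\frac{n(3n-2)}4$ | $\frac{n(3n-4)}4$ | $\frac{n(3n-2)}8$ |

*For $k=1$ the class has $P(n,c)$ elements, except that in type III with $c$ odd it has $B(r,r;\frac{c-1}2)B(r,r;\frac{c+1}2)$ elements. For $k=3$ the class has*
$$
3^{\epsilon(n)}\,\bigl|P\bigl(n,\tfrac23-n\bigr)\bigr|
$$
*elements.*

The proofs occupy the next three sections. We take the parameters to be generic; the identities extend by continuity.

## 3. Paths of lozenges, determinants, and Pfaffians

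Let $Z(S)$ be the generating function of the perfect matchings of $G-S$ or of $G^+-S$, without the amendment. The *evaluation points* $\theta_j$ are the entries of $\alpha$ for $G$, and the entries of $\mathbf x$ for $G^+$.

To each port we attach a function. For $k=1$ let $f_p(\theta)=e^{ip\theta}$. For $k=3$ and $p>0$ let
$$
f_p(\theta)=\frac{\prod_{t<p}\sin(\theta-\alpha_t)}{\prod_{t\le p}\sin(\eta-\theta-\beta_t)},\qquad
f_{-p}(\theta)=\frac{\prod_{t<p}\sin(\alpha_t-\theta)}{\prod_{t\le p}\sin(\eta+\theta+\gamma_t)}. \tag{3.1}
$$
Write $\hat f(\theta)=f(\theta)+(-1)^nf(-\theta)$. Put
$$
\Delta^+(x)=\prod_{t=n-1,n-3,\dots}\ \prod_{j<t}\sin(\alpha_t-\alpha_j).
$$
This equals $\nabla(x)\prod_j\sin2x_j$, multiplied by $\prod_j\sin x_j$ if $n$ is even.

**Proposition 3.1.** *List the ports in increasing order. For $G$ and for $G^+$, respectively, we have*
$$
Z(S)\doteq\frac{N}{\Delta(\alpha)}\det\bigl(f_p(\theta_j)\bigr)_{j,\,p\in S},\qquad
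Z(S)\doteq\frac{N^+}{\Delta^+(x)}\det\bigl(\hat f_p(\theta_j)\bigr)_{j,\,p\in S}.
$$
*Here $N=N^+=1$ for $k=1$, while for $k=3$*
$$
N=\prod_{v\le t\le n}\sin(\eta-\alpha_t-\beta_v)\sin(\eta+\alpha_t+\gamma_v),\qquad N^+=\prod_{v\le t<n}\sin(\eta-\alpha_t-\beta_v).
$$

*Proof.* We attach a function $M_y$ to every white triangle $y$. If $k=1$ and $y$ has abscissa $p$ and lies in row $t$, let
$$
M_y(\theta)=e^{ip\theta}\prod_{j<t}2i\sin(\theta-\alpha_j).
$$
If $k=3$, give the label $(u,v)$ to the white triangle below the black triangle $(u,v)$, and the labels $(0,p)$ and $(p,0)$ to the ports $p$ and $-p$. Let
$$
M_{(u,v)}(\theta)=\frac{\prod_{j<u+v}\sin(\theta-\alpha_j)}{\prod_{j\le v}\sin(\eta-\theta-\beta_j)\prod_{j\le u}\sin(\eta+\theta+\gamma_j)} .
$$
At the ports we recover the functions $f_p$, except that $M_{(p,0)}=(-1)^{p-1}f_{-p}$.

The three neighbors of a black triangle satisfy
$$
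R\,M_{\rm right}=L\,M_{\rm left}+D\,M_{\rm below}. \tag{3.2}
$$
This is immediate for $k=1$. For $k=3$ the neighbors are $(u-1,v)$, $(u,v-1)$ and $(u,v)$, and (3.2) reduces to
$$
\sin(\eta-\alpha_t-\beta_v)\sin(\eta+\theta+\gamma_u)-\sin(\eta+\alpha_t+\gamma_u)\sin(\eta-\theta-\beta_v)=\sin(2\eta-\beta_v+\gamma_u)\sin(\theta-\alpha_t).
$$

For $G^+$ replace $M$ by $\hat M$. At a white triangle on the axis, $M$ has parity $(-1)^{n-1}$ in $\theta$, so $\hat M=0$ there. In both graphs, the functions of the white triangles just below the last row vanish at all evaluation points. Hence, at these points, (3.2) remains true when neighbors outside the graph are omitted.

Call a white vertex a *sink* if it has no black left neighbor in the graph. There is one sink $z_t$ in each row $t$ of $G$, and one in each of the rows $t=n-1,n-3,\dots$ of $G^+$. From every other white vertex draw arcs to the left and lower neighbors of its black left neighbor, with weights $L/R$ and $D/R$. By (3.2), $M_y$ is the linear combination of the $M_{z_t}$ whose coefficients are the generating functions of paths from $y$ to $z_t$.

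Superimpose a perfect matching of the graph minus $S$ on the matching that uses all right edges. This gives a bijection with families of non-intersecting paths from $S$ to the sinks, and it divides weights by the product $\prod R$ over all black vertices.

By planarity the paths join ports to sinks in order, with one exception. If $k=3$, a port $-p\in S$ is itself the sink $z_p$, and it contributes $p-1$ inversions. This sign is the one built into $f_{-p}$. The Lindström–Gessel–Viennot theorem [15], [7] therefore gives
$$
Z(S)=\frac{\prod R}{U}\,\det\bigl(f_p(\theta_j)\bigr),\qquad U=\det\bigl(M_{z_t}(\theta_j)\bigr), \tag{3.3}
$$
with hats in the case of $G^+$.

The determinant $U$ is triangular. It equals $\prod_tM_{z_t}(\alpha_t)$, with an extra factor 2 for $G^+$ when $n$ is even. The sines in the numerators of these entries give $\Delta(\alpha)$ or $\Delta^+(x)$. For $k=1$ the exponentials cancel against $\prod R$. For $k=3$ the denominators combine with $\prod R$ to give $N$ or $N^+$. To see the latter, note that the sink in row $t=2u-1$ of $G^+$ is $(u-1,u)$, and that $\alpha_{t-1}=-\alpha_t$. Its denominator thus supplies exactly the factors of $N^+$ from rows $t-1$ and $t$ that are missing from $\prod R$. ∎

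We next sum over $S$. Put $\omega_p=1$ if $k=1$. For $k=3$ and $p>0$ put
$$
\omega_{\pm p}=\begin{cases}\sin\bigl(\eta\mp(\alpha_p+\beta_p)\bigr)&\text{in types I, III, IV,}\\ 2\cos(\frac\eta2\mp\alpha_p)&\text{in types II, V.}\end{cases}
$$
The amendment divides the weight by $\omega_p$ for every port $p\notin S$, where in type III only positive ports count. Equivalently, it multiplies by $\prod_{p\in S}\omega_p$ and divides by the product of all the $\omega_p$.

Write $f\wedge g$ for $f(\theta)g(\phi)-g(\theta)f(\phi)$, and let $f'_p$ belong to the second sector. Define the *kernels*
$$
K_{\rm I}=\sum_p\omega_pf_p(\theta)f'_p(\phi),\qquad 
K_{\rm II}=\sum_{p<q}\omega_p\omega_q\,f_p\wedge f_q,\qquad 
K_{\rm III}=\sum_{p>0}\omega_p\,f_{-p}\wedge f_p .
$$
Define $K_{\rm IV}$ and $K_{\rm V}$ like $K_{\rm I}$ and $K_{\rm II}$, using the ports of $G^+$ and the functions $\hat f_p$.

Let $\Sigma=\det K(\theta_j,\theta'_l)$ in types I and IV, and $\Sigma=\operatorname{Pf}K(\theta_j,\theta_l)$ in the other types. If the number of points is odd, the matrix in the Pfaffian is bordered by a column $J(\theta_j)$ and the corresponding row, where
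$$
J_{\rm II}=\sum_p\omega_pf_p,\qquad J_{\rm III}=f_0,\qquad J_{\rm V}=\sum_p\omega_p\hat f_p .
$$
Finally, let $\sigma(\theta)=\sin k\theta/\sin\theta$. Let $\xi=1$ for $k=1$, and $\xi(\theta)=\sin(\frac\eta2-\theta)\sin(\frac\eta2+\theta)$ for $k=3$.

**Proposition 3.2.** *In each type $Z\doteq\Lambda\Sigma$, where*
$$
\Lambda_{\rm I}=\frac{\prod_{j,l}\sigma(\alpha_j+\alpha_l')}{\Delta(\alpha)\Delta(\alpha')},\qquad
\Lambda_{\rm II}=\frac{\prod_j\xi(\alpha_j)\prod_{j<l}\sigma(\alpha_j+\alpha_l)}{\Delta(\alpha)},\qquad
\Lambda_{\rm III}=\frac{\prod_{j<l}\sigma(\alpha_l-\alpha_j)}{\Delta(\alpha)},
$$
$$
\Lambda_{\rm IV}=\frac{\prod_j\sigma(x_j)\sigma(x_j')\prod_{j,l}\sigma(x_j+x'_l)\sigma(x_j-x'_l)}{\Delta^+(x)\Delta^+(x')},\qquad
\Lambda_{\rm V}=\frac{\prod_j\xi(x_j)\sigma(x_j)\prod_{j<l}\sigma(x_l+x_j)\sigma(x_l-x_j)}{\Delta^+(x)}.
$$

*Proof.* Insert Proposition 3.1 into the sum over $S$. In types I and IV use the Cauchy–Binet formula.

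In types II and V use the theorem of Okada [17] and Stembridge [23]. It states that the sum of the maximal minors of a matrix with columns $g_p$ is the Pfaffian of $\sum_{p<q}g_p\wedge g_q$, bordered by $\sum_p g_p$ if the number of rows is odd.

In type III, regrouping the columns into pairs $(-p,p)$ has a sign independent of $S$. The sum is therefore the $r$-th divided exterior power of $K_{\rm III}$, multiplied by $f_0$ if $n$ is odd. This is the Pfaffian $\Sigma$, up to sign.

What remains is the product of the prefactors in Proposition 3.1, divided by the product of the $\omega_p$. For $k=3$ it takes the stated form because $4\sin(\eta-\theta)\sin(\eta+\theta)=\sigma(\theta)$. ∎

## 4. Equality of the kernels for the trapezoid and the triangle

Put $s=\theta+\phi$, $d=\phi-\theta$ and
$$
\Phi_a^\pm=\sin as\,\sin d\pm\sin ad\,\sin s .
$$
For $S_a=\sin a\theta$ and $C_a=\cos a\theta$, the addition formulas give
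$$
S_{a-1}\wedge S_{a+1}=\Phi_a^-,\qquad C_{a-1}\wedge C_{a+1}=-\Phi^+_a. \tag{4.1}
$$
We also use the elementary identity
$$
\sum_{1\le p<q\le m}(g_p-g_{p-1})\wedge(g_q-g_{q-1})=\sum_{p=1}^m g_{p-1}\wedge g_p+g_m\wedge g_0 . \tag{4.2}
$$

**Proposition 4.1.** *Let $k=1$, and let $\varepsilon$ be the sign of $(-1)^n$. Then*
$$
K_{\rm I}=\frac{\sin\mu s}{\sin s},\qquad
K_{\rm II}=\frac{\Phi^-_\mu}{2i\sin\theta\sin\phi\sin s},\qquad
K_{\rm III}=2i\,\frac{\sin\nu d\,\sin\nu'd}{\sin d},
$$
$$
K_{\rm IV}=\frac{\Phi_\mu^\varepsilon}{\sin s\sin d},\qquad
K_{\rm V}=\frac{\Phi^-_\nu\,\Phi^\varepsilon_{\nu'}}{\sin\theta\sin\phi\sin s\sin d}.
$$
*Moreover, $J_{\rm II}=\sin\mu\theta/\sin\theta$ and $J_{\rm III}=1$. The border $J_{\rm V}$ is $2\sin\nu\theta\cos\nu'\theta/\sin\theta$ for even $n$, and $2i\sin\nu\theta\sin\nu'\theta/\sin\theta$ for odd $n$.*

*Proof.* Summing over the ports, we have
$$
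\sum_pe^{ipy}=\frac{\sin\mu y}{\sin y},\qquad \sum_{p>0}\sin py=\frac{\sin\nu y\,\sin\nu'y}{\sin y}.
$$
This gives the borders and the kernels of types I, III and IV.

In type II, write $2i\sin\theta\,f_p=e^{i(p+1)\theta}-e^{i(p-1)\theta}$. By (4.2),
$$
-4\sin\theta\sin\phi\,K_{\rm II}=2i\sin d\sum_pe^{ips}-2i\sin\mu d .
$$

In type V with $n$ even, $\sin\theta\,\hat f_p=S_{p+1}-S_{p-1}$. By (4.1) and (4.2), $\sin\theta\sin\phi\,K_{\rm V}=\sum_{p>0}\Phi_p^-$. With $n$ odd, $\sin\theta\,\hat f_p=-i(C_{p+1}-C_{p-1})$, and we obtain instead
$$
\sum_{p>0}\Phi_p^+-C_\mu\wedge C_1,\qquad\text{where}\quad C_\mu\wedge C_1=\sin\nu's\,\sin\nu d+\sin\nu s\,\sin\nu'd .
$$
After the sums are evaluated, each expression is the expansion of $\Phi^-_\nu\Phi^\varepsilon_{\nu'}/(\sin s\sin d)$. ∎

The expressions in Proposition 4.1 make sense for all real $\mu,\nu,\nu'$. We denote them by $K^*$ and $J^*$.

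For $k=3$ the sums telescope, as in the Christoffel–Darboux formula.

**Lemma 4.2.** *Let $f_1,\dots,f_m$ be given by (3.1), and let $f'_p$ be obtained by exchanging $\alpha$ and $\beta$. If $\theta$ is one of $\alpha_1,\dots,\alpha_m$, then*
$$
\sum_{p=1}^m\sin(\eta-\alpha_p-\beta_p)f_p(\theta)f_p'(\phi)=\frac1{\sin(\eta-s)}. \tag{4.3}
$$
*Suppose in addition that $\beta=\alpha$ and that $\phi$ is one of $\alpha_1,\dots,\alpha_m$. Then $g_p=2\cos(\frac\eta2-\alpha_p)f_p$ satisfies*
$$
\sum_pg_p(\theta)=\frac1{\sin(\frac\eta2-\theta)},\qquad
\sum_{p<q}g_p\wedge g_q=\Omega(\theta,\phi):=\frac{\sin d}{\sin(\eta-s)\sin(\frac\eta2-\theta)\sin(\frac\eta2-\phi)}. \tag{4.4}
$$

*Proof.* Let $\Pi_p(\theta)=\prod_{t\le p}\sin(\theta-\alpha_t)/\sin(\eta-\theta-\beta_t)$, and define $\Pi'_p$ likewise. Then $\Pi_0=1$ and $\Pi_m(\theta)=0$. The addition formulas give
$$
\Pi_{p-1}(\theta)\Pi'_{p-1}(\phi)-\Pi_p(\theta)\Pi'_p(\phi)=\sin(\eta-s)\sin(\eta-\alpha_p-\beta_p)f_p(\theta)f'_p(\phi),
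$$
and (4.3) follows. For $\beta=\alpha$ they also give
$$
\Pi_{p-1}-\Pi_p=\sin(\tfrac\eta2-\theta)\,g_p,\qquad
\Pi_{p-1}\wedge\Pi_p=\sin d\,\sin(\eta-2\alpha_p)f_p(\theta)f_p(\phi).
$$
Now (4.4) follows from (4.2) and (4.3). ∎

The next result is the source of the fractional height.

**Proposition 4.3.** *Let $k=3$ and $\rho=\sigma/(2\xi)$. Take $\mu=\frac23$ and $\nu=\nu'=\frac13$ in $K^*$ and $J^*$. At the evaluation points,*
$$
\frac{K(\theta,\phi)}{K^*(3\theta,3\phi)}=\begin{cases}2\sqrt3&\text{in types I, IV,}\\ i\sqrt3\,\rho(\theta)\rho(\phi)&\text{in type II,}\\ -2i&\text{in type III,}\\ \rho(\theta)\rho(\phi)&\text{in type V.}\end{cases}
$$
*In types II and V we also have $J(\theta)=\rho(\theta)J^*(3\theta)$.*

*Proof.* Since $\eta=\pi/3$, we have
$$
\frac1{\sin(\eta\mp y)}=\frac{\sqrt3\sin2y\pm2\sin^2y}{\sin3y}. \tag{4.5}
$$
In types I–III, $f_{-p}$ arises from $f_p$ by negating $\theta$ and all parameters. In type III this says that $f_{-p}(\phi)=f'_p(-\phi)$, in the notation of Lemma 4.2. Thus (4.3) and (4.5) give
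$$
K_{\rm I}=\frac1{\sin(\eta-s)}+\frac1{\sin(\eta+s)}=2\sqrt3\,\frac{\sin2s}{\sin3s},\qquad
K_{\rm III}=\frac1{\sin(\eta-d)}-\frac1{\sin(\eta+d)}=\frac{4\sin^2d}{\sin3d},
$$
$$
K_{\rm IV}=\sum_{\pm,\pm}\frac1{\sin(\eta\pm\theta\pm\phi)}=2\sqrt3\left(\frac{\sin2s}{\sin3s}+\frac{\sin2d}{\sin3d}\right).
$$
These are the assertions for types I, III and IV.

By (4.4), both borders equal
$$
\frac1{\sin(\frac\eta2-\theta)}+\frac1{\sin(\frac\eta2+\theta)}=\frac{\cos\theta}{\xi(\theta)}=\rho(\theta)\,\frac{\sin2\theta}{\sin3\theta},
$$
as asserted.

Put $\Xi=\xi(\theta)\xi(\phi)$. Then $\Xi\,\Omega=\sin d\,(\cos d-\cos(\eta+s))/(2\sin(\eta-s))$. Separating even and odd parts with (4.5), we find
$$
\Omega(\theta,\phi)-\Omega(-\theta,-\phi)=\frac{\sqrt3\sin s\sin d\,(2\cos s\cos d-\cos2s)}{\Xi\sin3s}, \tag{4.6}
$$
$$
\Omega(\theta,\phi)+\Omega(-\theta,-\phi)=\frac{4\cos\theta\cos\phi\,\sin^2s\,\sin d}{\Xi\sin3s}. \tag{4.7}
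$$

In type II, the pairs of ports with equal signs contribute (4.6). By (4.4), the pairs with opposite signs contribute $\sin\eta\sin d/\Xi$. Since $\sin3s=(1+2\cos2s)\sin s$, the total is
$$
K_{\rm II}=\frac{\sqrt3\sin s\sin d\,(2\cos s\cos d+\frac12)}{\Xi\sin3s}.
$$
The assertion now follows from
$$
\sin2s\sin3d-\sin2d\sin3s=8\sin\theta\sin\phi\sin s\sin d\,(2\cos s\cos d+\tfrac12).
$$

In type V the kernel is $\sum_{\pm,\pm}\Omega(\pm\theta,\pm\phi)$. This is (4.7) plus the same expression with $s$ and $d$ exchanged. Hence
$$
K_{\rm V}=\frac{4\cos\theta\cos\phi\sin s\sin d\,(\sin s\sin3d+\sin d\sin3s)}{\Xi\sin3s\sin3d}.
$$
The assertion follows from $\sin s\sin3d-\sin d\sin3s=4\sin2\theta\sin2\phi\sin s\sin d$. ∎

## 5. Evaluation of the Pfaffians

For $X,X'\in\mathbb C^2$ write $[X,X']=X_1X'_2-X_2X'_1$. Given vectors $T_j,X_j\in\mathbb C^2$ for $1\le j\le2m$, let $V(T;X)$ be the determinant whose $j$-th row consists of the $2m$ products
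$$
T_{j,1}^{m-1-a}\,T_{j,2}^{a}\,X_{j,b},\qquad 0\le a<m,\quad b=1,2 .
$$
We need the following identity, stated here in homogeneous coordinates ([18, Theorem 4.7]; see also [9, Theorem 1.1]).

**Theorem 5.1** (Okada). *With a sign depending only on $m$,*
$$
\operatorname{Pf}\left(\frac{[X_j,X_l]\,[Y_j,Y_l]}{[T_j,T_l]}\right)_{1\le j,l\le2m}=\pm\frac{V(T;X)\,V(T;Y)}{\prod_{j<l}[T_j,T_l]}.
$$

Let $\Sigma^*$ be formed like $\Sigma$, from $K^*$ and $J^*$, at arbitrary points $\psi_j$ and $\psi_j'$. Let $h=\cos$ if $n$ is even and $h=\sin$ if $n$ is odd.

**Proposition 5.2.** *Let $\mu,\nu,\nu'$ be real, with $\nu'=\nu+1$ in type III if $n$ is odd. With constant factors independent of $\mu,\nu,\nu'$, we have*
$$
\Sigma^*_{\rm I}\doteq\frac{A^{\rm cis}_{E_n(\mu)\cup E_n(-\mu)}(\psi,-\psi')}{\prod_{j,l}\sin(\psi_j+\psi'_l)},\qquad
\Sigma^*_{\rm II}\doteq\frac{A^{\sin}_{E_n(\mu)}(\psi)}{\prod_j\sin\psi_j\prod_{j<l}\sin(\psi_j+\psi_l)},\qquad
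\Sigma^*_{\rm III}\doteq\frac{A^{\rm cis}_F(\psi)A^{\rm cis}_{F'}(\psi)}{\Delta(\psi)},
$$
$$
\Sigma^*_{\rm IV}\doteq\frac{A^h_{E_{2r}(\mu)}(\psi,\psi')}{\prod_{j,l}\sin(\psi_j+\psi_l')\sin(\psi_j-\psi'_l)},\qquad
\Sigma^*_{\rm V}\doteq\frac{A^{\sin}_{E_r(\nu)}(\psi)\,A^h_{E_r(\nu')}(\psi)}{\nabla(\psi)\prod_j\sin\psi_j}.
$$

*Proof.* For $g\in\{\sin,\cos,\operatorname{cis}\}$, attach to a point $\psi$ the vectors
$$
\mathbf e_a=(e^{-ia\psi},e^{ia\psi}),\qquad \mathbf v^g_a=\bigl(g((a-1)\psi),\,g((a+1)\psi)\bigr).
$$
In types I and IV we use both lists of points, the second one negated in type I. Let $\delta=(1,0)$ on the first list and $\delta=(0,1)$ on the second.

In types II and V, take the factor $1/\sin\psi_j$ out of the $j$-th row and column. By (4.1), every kernel is then a constant multiple of the entry in Theorem 5.1, with the following data.

| type | I | II | III | IV | V |
|---|---|---|---|---|---|
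| $T$ | $\mathbf e_1$ | $\mathbf v_1^{\cos}$ | $\mathbf e_1$ | $\mathbf v_1^{\cos}$ | $\mathbf v_1^{\cos}$ |
| $X$ | $\mathbf e_\mu$ | $\mathbf v_\mu^{\sin}$ | $\mathbf e_{\nu'}$ | $\mathbf v_\mu^{h}$ | $\mathbf v_\nu^{\sin}$ |
| $Y$ | $\delta$ | $\mathbf v_0^{\rm cis}$ | $\mathbf e_\nu$ | $\delta$ | $\mathbf v_{\nu'}^{h}$ |

When $Y=\delta$, the Pfaffian is $\pm\Sigma^*$ up to this constant, and $V(T;\delta)$ cancels the brackets $[T_j,T_l]$ within each list.

For $2m$ points we have
$$
V(\mathbf e_1;\mathbf e_a)=\pm A^{\rm cis}_{E_m(a)\cup E_m(-a)},\qquad V(\mathbf v_1^{\cos};\mathbf v_a^g)\doteq A^g_{E_{2m}(a)}.
$$
The first equality is the definition of $V$. The second follows by triangular column operations from $\mathbf v_1^{\cos}=(1,\cos2\psi)$ and
$$
2\cos2\psi\;g(b\psi)=g((b+2)\psi)+g((b-2)\psi).
$$
Since $A^{\rm cis}_{E_n(0)}\doteq\Delta$, this settles all cases without a border.

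In types II and V, the border comes from one extra index with $T=X=Y=(1,-1)$. Indeed, the coordinates of $\mathbf v_a^g$ add up to $2\cos\psi\,g(a\psi)$, and those of $\mathbf v_1^{\cos}$ add up to $2\cos^2\psi$. The new entries are therefore a constant multiple of $\sin\psi\,J^*(\psi)$. After the column operations above, the extra row of $V$ has alternating entries $\pm1$. Adding to each column the next one leaves $\prod_j\cos\psi_j\cdot A^g_{E_{2m-1}(a)}$, up to a constant. The cosines from the two determinants cancel the new brackets in the denominator.

In type III, use an extra index with $T=X=(1,0)$ and $Y=(0,1)$. Its entries are $e^{i(\nu'-\nu-1)\psi}=1$. The extra rows of the two determinants delete the smallest element of $E_{r'}(-\nu')$ and of $E_{r'}(\nu)$, respectively. The new brackets give a factor $\prod_je^{-i\psi_j}$, up to sign. This factor shifts the first set of exponents to $F$, and the second set is $F'$. ∎

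*Proof of Theorem 2.1.* By Propositions 4.1 and 4.3, $\Sigma\doteq\Sigma^*$ at the points $\psi_j=k\theta_j$. There is one modification: for $k=3$, in types II and V, each $1/\sin\psi_j$ becomes $1/(\xi(\theta_j)\sin\theta_j)$.

Multiply the formulas of Proposition 5.2 by $\Lambda$. The factors $\xi$ cancel, and each factor $\sigma(y)$ turns a denominator $\sin ky$ into $\sin y$. This gives the theorem in types I–III, and in types IV and V for odd $n$.

For even $n$, the lists $\mathbf x$ and $\mathbf x'$ begin with 0. Subtracting adjacent columns shows that
$$
A^{\cos}_{E_m(a)}(0,\psi_2,\dots,\psi_m)\doteq\prod_{j\ge2}\sin\psi_j\cdot A^{\sin}_{E_{m-1}(a)}(\psi_2,\dots,\psi_m). \tag{5.1}
$$
Apply (5.1), treating the remaining zero (that of $\mathbf x'$, or that in $A^{\sin}$) as a limit. Then express the sine determinants through so and sp.

The factors involving two of the variables cancel against $\Lambda$ as before. In type IV, each single variable $y=x_j$ or $y=x'_j$ contributes
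$$
\frac{\sin ky\cdot\sin^2y\,\sin2y}{\sin^2ky}=\frac{\sin y\sin2y}{\sigma(y)} .
$$
In type V each $y=x_j$ contributes the same factor divided by $\xi(y)$. These factors also cancel against $\Lambda$. ∎

*Proof of Theorem 2.2.* Expansion at the origin gives Weyl's dimension products
$$
\mathrm{gl}_E(0)\doteq\prod_{a<a'}(a'-a),\qquad \mathrm{so}_E(0)\doteq\mathrm{sp}_E(0)\doteq\prod_aa\prod_{a<a'}(a'^2-a^2),
$$
where $a$ and $a'$ run over $E$. For our progressions they become
$$
\mathrm{gl}_{E_m(\lambda)\cup E_{m'}(-\lambda')}(0)\doteq B\bigl(m,m';\tfrac{\lambda+\lambda'-m-m'}2\bigr),
$$
$$
\mathrm{so}_{E_m(\lambda)}(0)\doteq B^\le(m;\lambda-m),\qquad \mathrm{sp}_{E_{m-1}(\lambda)}(0)\doteq B^<(m;\lambda-m).
$$
Note also that $B^\le(r;z)B^<(r';z)=B(r,r';z)$. For $k=1$, Theorem 2.1 now gives the stated numbers up to a factor independent of $c$. That factor is 1, because there is exactly one tiling when $c=0$.

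Now let $k=3$. When the parameters tend to zero, all edge weights become equal, and the $\omega_p$ tend to a common value $\omega$. By (3.3), the number of tilings is the limit of $|\Sigma/(U\omega^m)|$. Here $m$ is the number of factors $\omega_p$ attached to a set $S$. In types I and IV, $U$ stands for the product of the two sink determinants.

Let $U^*$ be the corresponding quantity for $k=1$. Proposition 5.2 holds for all real $\mu$, so the computation just made shows that $|\Sigma^*/U^*|$ tends to $|P(n,\mu-n)|$. We take $\mu=\frac23$ and $\psi=3\theta$, and compare the two limits.

A sink in row $t$ contributes to $|U^*/U|$ the factor $6^{t-1}\sin^t\eta=\frac12\,3^{3t/2-1}$. The total is
$$
\kappa=2^{-n}3^{n(3n-1)/4}\ \text{ for }G,\qquad \kappa^+=2^{-r}3^{r(3r-2)/2}\ \text{ for }G^+ .
$$
Further, $\rho(0)=6$. We have $\omega=\sqrt3/2$ in types I, III and IV, and $\omega=\sqrt3$ in types II and V. By Proposition 4.3, the ratio of the two limits in types I–V is, respectively,
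$$
\kappa^2\,4^n,\qquad \kappa\,(2\sqrt3)^n(\sqrt3)^r,\qquad \kappa\,(4/\sqrt3)^r,\qquad (\kappa^+)^2\,4^r,\qquad \kappa^+(2\sqrt3)^r .
$$
In each case this equals $3^{\epsilon(n)}$. ∎

## 6. Unequal sides

Only the unrestricted and the self-complementary plane partitions can live in a box with three different sides. These cases are specializations of Theorem 2.1.

Let $k=1$ and $\alpha'=0$. The lozenges given by left and right edges form $c$ paths starting at the bottom side. Hence $Z\prod_te^{ic\alpha_t}$ is the generating function in which $u_t=e^{2i\alpha_t}$ marks the left steps in row $t$. By Theorems 2.1 and 2.2, in types I and III it equals, respectively,
$$
s_{(c^n)}(u_1,\dots,u_n,1^n)\qquad\text{and}\qquad s_{(\lfloor c/2\rfloor^r)}(u)\,s_{(\lceil c/2\rceil^{r'})}(u),
$$
where $s_\lambda$ denotes a Schur function.

Put $u_t=0$ in the last $m$ rows and $u_t=1$ elsewhere. This forces the first $m$ steps of all paths, and in type III also their last $m$ steps. What remains is the hexagon of an $(n-m)\times n\times c$ box in type I, and of an $(n-2m)\times n\times c$ box in type III. Since $s_{(z^a)}(1^{a+b})=B(a,b;z)$, the respective numbers are
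$$
B(n,n-m;c)\qquad\text{and}\qquad B\bigl(r,r'-m;\lfloor \tfrac c2\rfloor\bigr)\,B\bigl(r',r-m;\lceil\tfrac c2\rceil\bigr).
$$
Every box has two sides of equal parity, so this completes the enumeration of all ten classes.

## 7. Concluding remarks

Theorem 2.1 contains multi-parameter forms of the four factorization identities of [3].

**Corollary 7.1.** *Let $n$ and $c$ be even, and let $k=1$ or $k=3$. Put $\alpha=(0,0,x,-x)$ and $\alpha'=(0,0,x',-x')$. Then*
$$
Z_{\rm I}(\alpha;\alpha')\doteq Z_{\rm II}(0,0,x,x')\,Z_{\rm IV}(x;x')\prod_j\sigma(x_j)\sigma(x'_j),\qquad
Z_{\rm III}(\alpha)\doteq Z_{\rm V}(x)^2\prod_j\sigma(x_j)^2 .
$$

*Proof.* Taking sums and differences of rows and of columns gives
$$
A^{\rm cis}_{E\cup-E}(\theta,-\theta)\doteq A_E^{\sin}(\theta)A_E^{\cos}(\theta).
$$
If $\theta_1=0$, then (5.1) turns this into
$$
\mathrm{gl}_{kE_m(a)\cup kE_m(-a)}(\theta,-\theta)\doteq\mathrm{so}_{kE_m(a)}(\theta)\;\mathrm{sp}_{kE_{m-1}(a)}(\theta_2,\dots,\theta_m)\prod_{j\ge2}\sigma(\theta_j). \tag{7.1}
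$$
Apply (7.1) with $(m,a)=(n,\mu)$ and with $(m,a)=(r,\nu)$. ∎

Formula (7.1) is a character factorization of the kind found in [5]. For $k=3$, the first identity of the corollary lifts the cyclic analogue of the factorization in [6]. The second lifts the identity proved directly by Ciucu [2].

There is also a consequence for alternating sign matrices. Let $Z_{\rm ASM}(\alpha_1,\dots,\alpha_{2r})$ be the partition function of the six-vertex model on an $r\times r$ grid with domain wall boundary conditions. The weights at the vertex $(j,l)$ are $\sin(\eta\pm(\alpha_j-\alpha_{r+l}))$ for the two kinds of zero entries, and $\sin\eta$ for nonzero entries. Stroganov [26] and Okada [19] proved that
$$
Z_{\rm ASM}\doteq\mathrm{gl}_{3E_r(1/3)\cup3E_r(-1/3)} .
$$
By Theorem 2.1 and (7.1), for $k=3$ and $n=2r$ we therefore have
$$
Z_{\rm III}(\alpha)\doteq Z_{\rm ASM}(\alpha)^2,\qquad Z_{\rm V}(x)\prod_j\sigma(x_j)\doteq Z_{\rm ASM}(0,0,x,-x).
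$$
The first identity involves all $2r$ spectral parameters. The second relates totally symmetric self-complementary plane partitions to alternating sign matrices with $r-1$ free parameters.

Our argument is not bijective, and it does not give the $q$-enumerations by volume of the cyclically symmetric and totally symmetric classes. We also have no cyclic counterpart of the holes of [6]. It would be interesting to know whether Proposition 4.3 extends in any of these directions.
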